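\documentclass{amsart}

\usepackage{amssymb}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\normal}{\unlhd}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{FPFTheorem}{The Fixed Point Free Theorem}
\newtheorem*{MainTheorem}{The Main Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[The Fixed Point Free Theorem]{A classification-free proof of the Fixed Point Free Theorem}
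\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite group is solvable if it admits a fixed point free automorphism, or a fixed point free group of automorphisms of coprime order. In this generality the result has been known only as a consequence of the Classification of the Finite Simple Groups. We prove it by $2$-local analysis, without the Classification and without a $K$-group hypothesis. In the coprime case it is enough that the fixed point subgroup has odd order.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
One of the oldest problems on automorphisms of finite groups is the fixed point free automorphism conjecture. It asserts that if $A$ acts on $G$ with $C_G(A)=1$, and $A$ is cyclic or has order coprime to $|G|$, then $G$ is solvable. Thompson \cite{T1} settled the case where $A$ has prime order. Later direct proofs dealt with cyclic groups of order $4$ \cite{GH}, with elementary abelian groups \cite{Mar}, and with coprime automorphisms whose order is a product of two or three distinct primes \cite{Ral,Row1}. The full conjecture was eventually verified by inspecting the known simple groups; see \cite{Row2} for the cyclic case. As far as we know, no proof avoiding the Classification has been given.

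Flavell \cite{F1,F2} has developed a general theory of automorphisms of finite groups, from which he derives the Signalizer Functor Theorem. That theory assumes that the groups involved are $K$-groups, and the introduction to \cite{F1} looks forward to a more abstract study of automorphisms. The conjecture is a natural test for such a study. We prove the following, with no appeal to the Classification.

\begin{FPFTheorem}
Let the finite group $A$ act on the finite group $G$. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $A$ is cyclic and $C_G(A)=1$.
\item[(b)] $A$ and $G$ have coprime orders and $C_G(A)$ has odd order.
\end{enumerate}
Then $G$ is solvable.
\end{FPFTheorem}

The two cases are treated together. An \emph{$A$-invariant section} of $G$ is a quotient $X/Y$ with $Y\normal X\le G$ and both $X$ and $Y$ invariant under $A$. We call the action of $A$ on $G$ \emph{admissible} if $A$ normalizes a Sylow $2$-subgroup of $G$ and no $A$-invariant section of $G$ has an $A$-invariant conjugacy class of involutions.

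\begin{MainTheorem}
If $A$ acts admissibly on the finite group $G$ then $G$ is solvable.
\end{MainTheorem}

There is an immediate consequence for signalizer functors. Let $A$ be elementary abelian of rank at least $3$, let $\theta$ be an $A$-signalizer functor on a finite group and suppose that $\theta(A)$ has odd order. Since $\theta(A)=C_{\theta(a)}(A)$, each $\theta(a)$ is solvable by (b). Glauberman's Theorem \cite{Gl} then shows that $\theta$ is complete. Thus the $K$-group hypothesis of \cite{F2} is not needed for these functors.

We stress that the novelty lies in the independence from the Classification. We do use the Odd Order Theorem \cite{FT}, which is the case $A=1$ of the Main Theorem. The other substantial results used are Goldschmidt's theorem on strongly closed abelian subgroups, two pushing up theorems and a theorem of Huppert. They are stated in \S\ref{prel}, and none of them has a $K$-group hypothesis.

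The direct proofs mentioned above work mainly with $A$-invariant subgroups. For general $A$ there are too few of these, so we work with arbitrary $2$-local subgroups and bring in $A$ only at the beginning and the end. Several ideas are borrowed. The counting in \S\ref{u} is in the manner of Stellmacher \cite{St2}. The choice of an extremal local subgroup in \S\ref{lp} and its analysis in \S\ref{b} are modelled on Henke's work on fusion systems \cite{He}, and Lemma~\ref{b:3} is Baumann's argument \cite{Ba}. Dihedral subgroups like those of \S\ref{d} occur in the work of Andersen, Oliver and Ventura \cite{AOV}.

After the general results of \S\ref{prel} and \S\ref{s}, a minimal counterexample is introduced in \S\ref{m}, where the remaining argument is outlined.

\section{Preliminaries}\label{prel}
All groups are finite. Elementary facts about coprime action, as found in \cite{KS}, are used freely. We write $O(X)$ for the largest normal subgroup of $X$ of odd order. The group $X$ has \emph{characteristic $2$} if $C_X(O_2(X))\le O_2(X)$.

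\begin{Lemma}\label{p:1}
Under hypothesis (a) or (b) of the Fixed Point Free Theorem, the action of $A$ on $G$ is admissible.
\end{Lemma}
\begin{proof}
Each hypothesis is inherited by every $A$-invariant section $X$. Moreover $A$ has a fixed point on every set on which $XA$ acts with $X$ transitive. In case (a) this holds because $x\mapsto x(x^a)^{-1}$ is a bijection of $X$, where $A=\gen{a}$. In case (b) it is Glauberman's Lemma, which applies by the Odd Order Theorem. Apply this to the Sylow $2$-subgroups of $G$ and to any $A$-invariant class of involutions of $X$.
\end{proof}

So it suffices to prove the Main Theorem. Note that admissibility passes to quotients by $A$-invariant normal subgroups, and to $A$-invariant subgroups in which $A$ normalizes a Sylow $2$-subgroup. It also implies that $A$ fixes no involution in any $A$-invariant section.

Let $T$ be a $2$-group. The set of elementary abelian subgroups of $T$ of maximal order $2^{d(T)}$ is denoted by $\cA(T)$, and $\Omega Z(T)$ is the subgroup generated by the central involutions. Put
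\[
J(T)=\gen{\cA(T)},\qquad B(T)=C_T(\Omega Z(J(T))),\qquad
\mu(T)=\bigl(d(T),|J(T)|,|B(T)|\bigr).
\]
The group $\Omega Z(J(T))$ is the intersection of the members of $\cA(T)$. The triples $\mu(T)$ are ordered lexicographically.

\begin{Lemma}\label{p:2}
Let $T\le S$ be $2$-groups.
\begin{enumerate}
\item[(a)] $\mu(T)\le\mu(S)$, with equality if and only if $B(T)=B(S)$. The first two coordinates agree if and only if $J(T)=J(S)$.
\item[(b)] If $B(T)\ne B(S)$ then $\mu(N_S(B(T)))>\mu(T)$.
\item[(c)] If $J(T)\ne J(S)$ then $J(N_S(J(T)))\ne J(T)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) is clear. If the conclusion of (b) or (c) fails then the normalizer in question is self-normalizing in $S$, so it equals $S$.
\end{proof}

\begin{Lemma}\label{p:3}
Let $V$ be the natural module in characteristic $2$ for $\SL_2(2^n)$, or for $\Sym(m)$ with $m$ odd. Let $E\ne1$ be an elementary abelian $2$-subgroup of that group. Then $|V:C_V(E)|\ge|E|$. If equality holds then $E$ is a Sylow $2$-subgroup of $\SL_2(2^n)$, respectively $E$ is generated by transpositions.
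\end{Lemma}
\begin{proof}
In the first case the index is $2^n$. In the second it is $\prod 2^{m_i-1}$, where the $m_i$ are the orbit lengths of $E$, whereas $|E|\le\prod m_i$.
\end{proof}

We now state the results that are quoted.

\begin{Theorem}[Goldschmidt \cite{Go}]\label{p:4}
Let $G$ be a direct product of nonabelian simple groups. Suppose that $W$ is an abelian subgroup of $S\in\Syl_2(G)$, that $W$ is strongly closed in $S$ with respect to $G$ and that $G=\gen{W^G}$. Then each simple factor of $G$ is $\mathrm L_2(2^n)$, $\mathrm{Sz}(2^n)$, $\mathrm U_3(2^n)$, $\mathrm L_2(q)$ with $q\equiv\pm3 \bmod 8$, or a group of Janko--Ree type. In particular each simple factor has a single class of involutions.
\end{Theorem}

The next result is the Local $C^{**}(G,T)$-Theorem for minimal parabolic groups. It goes back to Aschbacher \cite{As}. The proof in \cite{BHS} makes no $K$-group assumption.

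\begin{Theorem}[Bundy, Hebbinghaus and Stellmacher \cite{BHS}]\label{p:5}
Let $L$ have characteristic $2$ and let $T\in\Syl_2(L)$. Suppose that $T$ lies in a unique maximal subgroup of $L$ and that neither $\Omega Z(T)$ is central nor $J(T)$ is normal in $L$. Set $V=\Omega Z(O_2(L))$, $\br L=L/C_L(V)$ and $\Sigma=\br{\gen{J(T)^L}}$. Then:
\begin{enumerate}
\item[(a)] $\br L=\Sigma\br T$ and $\Sigma=\Sigma_1\times\cdots\times\Sigma_r$, the factors being permuted transitively by $T$.
\item[(b)] $V=C_V(\Sigma)V_1\cdots V_r$, where $V_i=[V,\Sigma_i]$ and $[V_i,\Sigma_j]=1$ for $i\ne j$.
\item[(c)] $\Sigma_i\cong\SL_2(2^n)$ or $\Sym(2^n+1)$, and $V_i/C_{V_i}(\Sigma_i)$ is a natural module.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Baumann \cite{Ba}, Niles \cite{Ni}; see \cite{St1}]\label{p:6}
Let $T\in\Syl_2(L)$. Suppose that the Frattini quotient of $L/O_2(L)$ is isomorphic to $\SL_2(2^n)$ and that no nontrivial characteristic subgroup of $T$ is normal in $L$. Then $L$ has at most one noncentral chief factor below $O_2(L)$.
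\end{Theorem}

A \emph{Singer cycle} on an elementary abelian $2$-group is an automorphism that permutes the nonidentity elements in a single cycle.

\begin{Lemma}\label{p:7}
Two Singer cycles that generate a solvable group commute.
\end{Lemma}
\begin{proof}
By Huppert's classification of the solvable $2$-transitive groups \cite{Hu}, they lie in $\Gamma\mathrm L_1(2^n)$. An element inducing a field automorphism of order $k>1$ has order at most $k(2^{n/k}-1)<2^n-1$. So both lie in $\GL_1(2^n)$.
\end{proof}

\begin{Lemma}[Thompson {\cite[Lemma~5.34]{T2}}]\label{p:8}
Let the elementary abelian group $E$ of order $2^k$ act faithfully on the solvable group $F$ of odd order. Then $FE$ has a subgroup $D_1\times\cdots\times D_k$ containing $E$, where each $D_i$ is dihedral of order twice an odd prime.
\end{Lemma}

\section{Solvable groups}\label{s}
Admissibility forces $2$-subgroups of a solvable group to have small fixed point spaces. In this section we prove:

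\begin{Theorem}\label{s:1}
Let $A$ act admissibly on the solvable group $M$ and let $V$ be an $A$-invariant elementary abelian normal $2$-subgroup of $M$. Set $\br M=M/C_M(V)$ and assume that $O_2(\br M)=1$. Then
\[
|V:C_V(E)|>|E|^2
\]
for every elementary abelian $2$-subgroup $E\ne1$ of $\br M$.
\end{Theorem}

Let $\br S$ be an $A$-invariant Sylow $2$-subgroup of $\br M$ and set $F=F(\br M)$. Then $F$ has odd order and $\br S$ acts faithfully on $F$. The following observation will be used twice. Suppose that a $2$-group and an abelian group $Y$ of odd order act on a module in characteristic $2$. If the $2$-group normalizes $Y$ and permutes the weight spaces of $Y$ over $\br{\mathbb F}_2$ semiregularly, then the module is free for the $2$-group.

\begin{Lemma}\label{s:2}
There is no $x\in F$ with $|[V,x]|=4$.
\end{Lemma}
\begin{proof}
Let $X_1,\ldots,X_n$ be the subgroups of $F$ with $|[V,X_i]|=4$ and suppose $n\ge1$. Each has order $3$. Any two generate a $3$-group that embeds in $\GL_4(2)$, so they commute. If $X_j$ does not centralize $[V,X_i]$ then $[V,X_j]=[V,X_i]$, whence $X_j=X_i$. Thus the product of the groups $[V,X_i]$ is direct. Its elements with every component nontrivial form a single orbit of $X_1\cdots X_n$. This orbit is an $A$-invariant class of involutions in the inverse image of $X_1\cdots X_n$ in $M$, contrary to admissibility.
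\end{proof}

A noncyclic elementary abelian subgroup of $\GL_4(2)$ of odd order is a Sylow $3$-subgroup, and so contains an element whose commutator space has order $4$. Consequently:
\begin{equation}\label{eq:four}
\text{if $Y\le F$ is elementary abelian and $|[V,Y]|\le 16$ then $Y$ is cyclic.}
\end{equation}

\begin{Lemma}\label{s:3}
There is no involution $t\in\br S$ with $|[V,t]|\le4$.
\end{Lemma}
\begin{proof}
Let $P$ be generated by all such involutions and suppose $P\ne1$. Choose $R\le F$ minimal subject to being $\br SA$-invariant and not centralized by $P$. Then $R=[R,P]$ is an $\ell$-group for some odd prime $\ell$. Either $R$ is elementary abelian or $R'=\Phi(R)=Z(R)=C_R(P)$; see \cite[Theorem~2.4(i)]{F2}. We show that some element of $P$ inverts $R/\Phi(R)$. This yields an involution of $P/C_P(R)$ fixed by $A$, which is a contradiction. Let $\cT$ be the set of involutions $t\in\br S$ with $|[V,t]|\le4$ and $[R,t]\ne1$.

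Suppose $R$ is abelian and let $t\in\cT$. Then $t$ inverts $[R,t]$, so $[V,[R,t]]$ is a free $\gen{t}$-module and has order at most $16$. By \eqref{eq:four}, $|[R,t]|=\ell$. Write $R$ as a direct product of irreducible $P$-modules $R_i$. Each $t\in\cT$ acts nontrivially on just one $R_i$, so $P/C_P(R)$ is the direct product of the nontrivial groups $P/C_P(R_i)$. A central involution of $P/C_P(R_i)$ inverts $R_i$. Hence some element of $P$ inverts $R$.

Suppose $R$ is nonabelian and let $t\in\cT$. If $[R,t]$ were abelian then it would be inverted by $t$, and so would be a normal subgroup of $R$ meeting $Z(R)$ trivially. So $[R,t]$ is nonabelian and there are noncommuting $x,y\in R$ inverted by $t$. Set $K=\gen{x,y}$ and $V_t=[V,K]$. As $K\le\gen{t,t^x,t^y}$ we have $|V_t|\le2^6$. The only nonabelian Sylow subgroup of $\GL_6(2)$ of odd order is $3\wr3$, which has class $3$. It follows that $|K|=27$, that $V_t$ is an irreducible $K$-module of order $2^6$ and that $V_t=[V,K']$. Since $K'\le Z(R)$, both $V_t$ and $C_V(K')$ are $RP$-invariant. Also $R$ has class $2$, so $R=K\times C_R(V_t)$ and $K=C_R(V/V_t)$.

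Now $[V_t,t]$ is a nontrivial $K'$-module, so $[V,t]\le V_t$. Therefore $t$ centralizes $C_R(V_t)$, $K=[R,t]$ and $t$ inverts $K/K'$. Let $s\in\cT$. If $V_s=V_t$ then $[R,s]=K$. Otherwise $V_s\cap V_t=1$, so $[R,s]\le C_R(V_t)$ and $t$ centralizes $[R,s]$. The groups $[R,t]$ generate $R$. Choosing one $t$ for each of them and forming the product, we obtain an element that inverts $R/\Phi(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{s:1}]
Let $E\le\br S$ be a counterexample of minimal order $2^k$. By Lemma~\ref{s:3}, $k\ge2$. Minimality implies
\begin{equation}\label{eq:step}
|C_V(E_0):C_V(E)|\le2\quad\text{whenever $|E:E_0|=2$.}
\end{equation}
Apply Lemma~\ref{p:8} and write $D_i=\gen{x_i,t_i}$, with $x_i\in F$ and $t_i\in E$. For $I\subseteq\{1,\ldots,k\}$ let $V_I$ be the largest subspace of $V$ that is centralized by $x_j$ for all $j\notin I$ and on which $x_i$ is fixed point free for all $i\in I$. Then $V$ is the direct product of the $E$-invariant subspaces $V_I$, and $V_I$ is free for $\gen{t_i\mid i\in I}$.

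Set $E_i=\gen{t_j\mid j\ne i}$. If $i\in I$ and $V_I\ne1$ then $C_{V_I}(E_i)$ is a nontrivial free $\gen{t_i}$-module. So \eqref{eq:step} implies that the nonempty sets $I$ with $V_I\ne1$ partition $\{1,\ldots,k\}$, and that $|C_{V_I}(E)|=2$ and $x_i$ has order $3$ for each such $I$ and each $i\in I$. The dimension of $V_I$ is a multiple of $2^{|I|}$. It is at least $4$ if $|I|=1$, by Lemma~\ref{s:2}, and at least $8$ if $|I|=2$, by \eqref{eq:four}. In all cases $\dim V_I-1>2|I|$. Summing over $I$ gives $|V:C_V(E)|>2^{2k}$, a contradiction.
\end{proof}

\section{The minimal counterexample}\label{m}
For the rest of the paper, $G$ is a nonsolvable group of minimal order on which some group $A$ acts admissibly, and $S$ is an $A$-invariant Sylow $2$-subgroup of $G$. The Odd Order Theorem gives $S\ne1$.

\begin{Lemma}\label{m:1}
\begin{enumerate}
\item[(a)] $1$ and $G$ are the only $A$-invariant normal subgroups of $G$, and $G$ is a direct product of nonabelian simple groups.
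\item[(b)] Every proper $A$-invariant subgroup containing $S$ is solvable. This applies to $N_G(K)$ whenever $1\ne K\normal S$ and $K$ is $A$-invariant.
\end{enumerate}
\end{Lemma}
\begin{proof}
This follows from the minimality of $|G|$.
\end{proof}

We fix the notation
\[
Z=\Omega Z(S),\qquad W=\gen{Z^{N_G(J(S))}},\qquad H=N_G(W).
\]
Then $W\le\Omega Z(J(S))$, so $W$ lies in every member of $\cA(S)$.

\begin{Lemma}\label{m:2}
\begin{enumerate}
\item[(a)] If $E\le S$ is elementary abelian and $[W,E]\ne1$ then $|W:C_W(E)|>|E:C_E(W)|^2$.
\item[(b)] $W$ is not strongly closed in $S$ with respect to $G$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a). Set $N=N_G(J(S))$. The group $O_2(N/C_N(W))$ centralizes every $N$-conjugate of $Z$, so it is trivial. Apply Theorem~\ref{s:1}.

(b). Assume otherwise. By Lemma~\ref{m:1}(a) and Theorem~\ref{p:4}, each simple factor of $G$ has one class of involutions. Then the involutions of $G$ that project nontrivially into every factor form an $A$-invariant class, contrary to admissibility.
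\end{proof}

The argument now runs as follows. In \S\ref{u} we show that $H$ accounts for the fusion in every proper $A$-invariant subgroup containing $S$. By Lemma~\ref{m:2}(b) it does not account for all fusion. In \S\ref{lp} and \S\ref{b} the failure is traced to a local subgroup, which need not be $A$-invariant, having a single natural $\SL_2(q)$-module $U$. In \S\ref{l} we see that $U$ has a conjugate with which it does not commute. The resulting configurations are those found in $\mathrm L_3(2^n)$, in $\mathrm{Sp}_4(2^n)$ and in groups with dihedral Sylow $2$-subgroups. In \S\ref{w} and \S\ref{d} we show that they produce an $A$-invariant class of involutions.

\section{The Uniqueness Theorem}\label{u}
\begin{Theorem}[The Uniqueness Theorem]\label{u:1}
Let $M$ be a proper $A$-invariant subgroup of $G$ that contains $S$. Then $M=O(M)N_M(W)$.
\end{Theorem}

Set $\wt M=M/O(M)$, identify $S$ with its image and let $Q=O_2(\wt M)$. Since $M$ is solvable, $C_{\wt M}(Q)\le Q$. By the Frattini argument it suffices to show that $W\normal\wt M$.

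\begin{Lemma}\label{u:2}
$W\le Q$.
\end{Lemma}
\begin{proof}
Assume not. Choose $E\in\cA(S)$, so that $W\le E$. Then $W$ acts nontrivially on $F=F(\wt M/Q)$, a group of odd order generated by the centralizers of the subgroups of index $2$ in $E$. So there exist $E_1$ of index $2$ in $E$, $w\in W$ and $1\ne gQ\in C_F(E_1)$ such that $w$ inverts $gQ$. Note that $w\notin QE_1$.

Let $E_2=E_1^{g^i}$ for some $i$. Then $E_2\le QE_1\le S$ and $|E_2|=2^{d(S)-1}$. As $C_{E_2}(W)W$ is elementary abelian,
\[
|W:C_W(E_2)|\le|W:W\cap E_2|\le2\,|E_2:C_{E_2}(W)|.
\]
Lemma~\ref{m:2}(a) forces $[W,E_2]=1$, and then $|W:W\cap E_2|\le2$. So the proper subgroup $W_1=W\cap QE_1$ of $W$ lies in $E_2$, and is therefore centralized by $w^{g^i}$.

Set $D=\gen{w^{g^i}\mid i\in\mathbb Z}$. We have shown that $D$ centralizes $W_1$, and hence every $W_1^{g^i}$. Since $[Q,w]\le W\cap Q\le W_1$ it follows that $[Q,D,D]=1$. Thus $D$ is a $2$-group. But $DQ/Q$ contains $g^2Q$, a contradiction.
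\end{proof}

\begin{proof}[Proof of Theorem~\ref{u:1}]
Set $U=\gen{W^{\wt M}}$. Each conjugate $W^g$ is normal in $Q$. If $[W,W^g]\ne1$ then Lemma~\ref{m:2}(a), applied to $W^g$ and to $W^{g^{-1}}$, shows that each of $|W:C_W(W^g)|$ and $|W^g:C_{W^g}(W)|$ exceeds the other. So $U$ is elementary abelian.

Let $C=C_{\wt M}(U)$ and let $N$ be the inverse image of $O_2(\wt M/C)$. Let $E\in\cA(S)$ and set
\[
E_0=E\cap N,\qquad a=|E:E_0|,\qquad b=|E_0:E\cap C|,\qquad u=|U:C_U(E)|.
\]
The maximality of $|E|$ gives $u\le ab$.

Let $U_1,\ldots,U_n$ be the factors of an $\wt MA$-chief series of $U$. Then $N=\bigcap C_{\wt M}(U_i)$ and Theorem~\ref{s:1} applies to each $U_i$. Hence
\[
u\ge\prod|U_i:C_{U_i}(E)|\ge\prod|E:C_E(U_i)|^2\ge a^2,
\]
with $u>a^2$ if $a>1$.

Let $W_1,\ldots,W_m$ be the conjugates of $W$ in $\wt M$. Since $N=C(S\cap N)$ and $N\normal\wt M$, the group $N$ normalizes each $W_i$, and the inequality of Lemma~\ref{m:2}(a) holds for the action of the subgroups of $E_0$ on $W_i$. Define $E_i=C_{E_{i-1}}(W_i)$ for $1\le i\le m$. Then
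\[
|C_U(E_i):C_U(E_{i-1})|\ge|W_i:C_{W_i}(E_{i-1})|\ge|E_{i-1}:E_i|^2,
\]
the last inequality being strict if $E_i\ne E_{i-1}$. Hence $u\ge b^2$, with $u>b^2$ if $b>1$.

If $ab>1$ we obtain $u>ab$. So $ab=1$, and we deduce that $J(S)\le C$. The Frattini argument gives $\wt M=CN_{\wt M}(J(S))$. The second factor is the image of $N_M(J(S))$, which normalizes $W$. Thus $W\normal\wt M$.
\end{proof}

\begin{Definition}\label{u:3}
A \emph{morphism} is a map $P\to S$, where $P\le S$, induced by conjugation by an element of $G$. A morphism from $P$ onto $P$ is a \emph{$G$-automorphism} of $P$. A morphism is \emph{controlled} if it is induced by an element of $H$.
\end{Definition}

Composites, inverses and restrictions of controlled morphisms are controlled. By Lemma~\ref{m:2}(b), some morphism is not controlled.

\begin{Corollary}\label{u:4}
\begin{enumerate}
\item[(a)] If $1\ne K\normal S$ and $K$ is $A$-invariant then every morphism induced by an element of $N_G(K)$ is controlled.
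\item[(b)] If $Z\le P\le S$ then a morphism defined on $P$ is controlled provided that its restriction to $Z$ is controlled.
\end{enumerate}
\end{Corollary}
\begin{proof}
(a). Set $M=N_G(K)$ and suppose $g\in M$ and $P,P^g\le S$. By Theorem~\ref{u:1}, $g=yh$ with $y\in O(M)$ and $h\in M\cap H$. Then $P^y\le H$, so $P^y\le P(O(M)\cap H)$. By Sylow's Theorem there is $y_1\in O(M)\cap H$ with $yy_1\in N_{O(M)}(P)=C_{O(M)}(P)$. Thus $g\in C_G(P)H$.

(b). Let the morphism be induced by $g=ch$, where $c\in C_G(Z)$ and $h\in H$. Then $P^c\le C_H(Z)$, so $P^{ch_1}\le S$ for some $h_1\in C_H(Z)$. By (a), $ch_1\in C_G(P)H$. Hence $g\in C_G(P)H$.
\end{proof}

\section{Local pairs}\label{lp}
\begin{Definition}\label{lp:1}
A \emph{local pair} $(L,T)$ consists of $L\le G$ and $T\in\Syl_2(L)$ such that
\[
Z\le O_2(L)\le T\le S\quad\text{and}\quad C_L(O_2(L))\le O_2(L)O(L).
\]
The group of elements of $L$ that induce a controlled morphism on $O_2(L)$ is denoted by $L^c$. The pair is \emph{bad} if $L^c\ne L$.
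\end{Definition}

By Corollary~\ref{u:4}(b), $L^c=L\cap C_G(Z)H$. In particular $L^c$ contains $T$, $C_L(Z)$ and $O(L)$. If $O_2(L)\le L_1\le L$ and $T\cap L_1\in\Syl_2(L_1)$ then $(L_1,T\cap L_1)$ is a local pair, and it is bad if and only if $L_1\not\le L^c$.

A subgroup $K\le S$ is \emph{fully normalized} if $N_S(K)\in\Syl_2(N_G(K))$. By Sylow's Theorem, for any $K\le S$ there is a morphism defined on $N_S(K)$ that maps $K$ to a fully normalized subgroup.

\begin{Lemma}\label{lp:2}
Let $K\le S$ be fully normalized and set $L_K=N_G(K)\cap N_G(KC_S(K))$. Then $(L_K,N_S(K))$ is a local pair and $KC_S(K)\le O_2(L_K)$. The pair is bad if $K$ has an uncontrolled $G$-automorphism.
\end{Lemma}
\begin{proof}
Set $P=KC_S(K)$. Then $P\in\Syl_2(KC_G(K))$, so $N_G(K)=C_G(K)L_K$. Also $C_G(P)\normal L_K$ and $Z(P)\in\Syl_2(C_G(P))$, so $C_G(P)=Z(P)\times O(C_G(P))$. The assertions follow.
\end{proof}

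Alperin's Fusion Theorem \cite[Theorem~I.3.5]{AKO} states that every morphism is a composite of restrictions of $G$-automorphisms of fully normalized subgroups $P$ satisfying $C_S(P)\le P$. Hence bad pairs exist, and we may define
\[
\mu_0=\max\{\,\mu(T)\mid\text{$(L,T)$ is a bad pair}\,\}.
\]

\begin{Lemma}\label{lp:3}
Let $K,T\le S$.
\begin{enumerate}
\item[(a)] If $\mu(N_S(K))>\mu_0$ then every $G$-automorphism of $K$ is controlled.
\item[(b)] If $\mu(T)=\mu_0$ and $1\ne K$ is characteristic in $B(T)$ then every $G$-automorphism of $K$ is controlled.
\item[(c)] If $\mu(T)\ge\mu_0$ then every morphism defined on $T$ is controlled.
\end{enumerate}
\end{Lemma}
\begin{proof}
First suppose $\mu(T)>\mu_0$ and decompose a morphism defined on $T$ by Alperin's Theorem. Each subgroup $P$ that occurs contains a conjugate of $T$, so $\mu(N_S(P))>\mu_0$. By Lemma~\ref{lp:2} every $G$-automorphism of $P$ is controlled. So (c) holds in this case.

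(a). By the previous paragraph, $K$ is mapped to a fully normalized subgroup by a controlled morphism defined on $N_S(K)$. So we may assume that $K$ is fully normalized, and then Lemma~\ref{lp:2} applies.

(b). If $B(T)=B(S)$ use Corollary~\ref{u:4}(a). Otherwise use (a) and Lemma~\ref{p:2}(b).

(c). Let $P$ be as in the first paragraph and suppose that $P$ has an uncontrolled $G$-automorphism $\varphi$. Then $\mu_0\ge\mu(N_S(P))\ge\mu(P)\ge\mu(T)\ge\mu_0$. By (b) the restriction of $\varphi$ to $B(P)$ is controlled. Since $Z\le B(P)$, this contradicts Corollary~\ref{u:4}(b).
\end{proof}

\section{The Block Theorem}\label{b}
Choose a bad pair $(L,T)$ according to the following requirements, in this order:
\begin{enumerate}
\item[(i)] $\mu(T)=\mu_0$;
\item[(ii)] $|J(T):J(T)\cap O_2(L)|$ is minimal;
\item[(iii)] $|T|$ is maximal;
\item[(iv)] $|L|$ is minimal.
\end{enumerate}
This pair is kept for the rest of the paper, together with the notation
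\begin{gather*}
Q=O_2(L),\qquad V=\Omega Z(Q),\qquad J=J(T),\qquad B=B(T),\qquad R=J\cap Q,\\
\br L=L/C_L(V),\qquad \Sigma=\br{\gen{J^L}},\qquad U=[V,\Sigma],\qquad \wt U=U/C_U(\Sigma).
\end{gather*}

\begin{Theorem}[The Block Theorem]\label{b:1}
There is a power $q$ of $2$ such that the following hold.
\begin{enumerate}
\item[(a)] $\Sigma\cong\SL_2(q)$, $\wt U$ is a natural module and $\br J\in\Syl_2(\Sigma)$. Moreover $U=[U,O^2(\Sigma)]$, and $|U|=4$ if $q=2$.
\item[(b)] $C_T(U)=Q$, the group $JQ$ is the centralizer in $T$ of $C_{\wt U}(J)$, and $T/JQ$ is cyclic.
\item[(c)] $C_U(J)$ is the inverse image of $C_{\wt U}(J)$. If $E\in\cA(T)$ then $(E\cap Q)V\in\cA(T)$. In particular $UZ\le R$.
\item[(d)] There is a subgroup $X=O^2(X)$ of $L$, normalized by $B$, such that
\[
X\not\le L^c,\qquad B\in\Syl_2(XB),\qquad \br{XB}=\Sigma,\qquad [Q,X]=U,\qquad [\Phi(Q),X]=1.
\]
\end{enumerate}
\end{Theorem}

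By (iv), $L^c$ is the unique maximal subgroup of $L$ containing $T$. So if $N\normal L$ and $N\le L^c$ then the Frattini argument gives $T\cap N\le Q$. As $C_L(V)\le C_L(Z)\le L^c$, it follows that $C_T(V)=Q$, that $O_2(\br L)=1$ and that $Q$ maps onto $O_2(L/O(L))$. We have $C_L(\Omega Z(T))\le L^c$, and Lemma~\ref{lp:3}(b) gives
\begin{equation}\label{eq:char}
N_L(K)\le L^c\quad\text{whenever $K$ is characteristic in $B$ and $Z\le K$.}
\end{equation}
In particular $N_L(J)\le L^c$. So Theorem~\ref{p:5} applies to $L/O(L)$, and we adopt its notation.

\begin{Lemma}\label{b:2}
Parts (a), (b) and (c) of the Block Theorem hold, and $\br B=\br J$.
\end{Lemma}
\begin{proof}
The module $\wt V=V/C_V(\Sigma)$ is the direct product of natural modules $\wt V_i$ for the groups $\Sigma_i$. Let $E\in\cA(T)$ and let $E_i$ be the projection of $\br E$ into $\Sigma_i$. Since $(E\cap Q)V$ is elementary abelian, Lemma~\ref{p:3} gives
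\[
|\br E|\ge|V:V\cap E|\ge|V:C_V(E)|\ge|\wt V:C_{\wt V}(E)|\ge\prod|E_i|\ge|\br E|.
\]
Equality holds throughout. So $(E\cap Q)V\in\cA(T)$ and $C_V(E)$ is the inverse image of $C_{\wt V}(E)$. Also $\br E=\prod E_i$, with each nontrivial $E_i$ as in Lemma~\ref{p:3}. Consequently $V\le J$, the group $C_V(J)$ is the inverse image of $C_{\wt V}(J)$, and $\br J$ is the product of the nontrivial groups $\br J\cap\Sigma_i$. As $C_V(J)\le\Omega Z(J)$, we see that $B$ centralizes $C_{\wt V}(J)$.

We claim that if $\br M\le\br L$ satisfies
\[
\br B\le\br T\cap\br M\in\Syl_2(\br M)\quad\text{and}\quad\br L=\gen{\br M,\br T}
\]
then $\br J\cap O_2(\br M)=1$. Indeed, let $Q_0$ and $T_0$ be the inverse images in $T$ of $O_2(\br M)$ and $\br T\cap\br M$. Let $M_0$ be the normalizer of $Q_0$ in the inverse image of $\br M$. By the Frattini argument $M_0$ maps onto $\br M$, so $(M_0,T_0)$ is a bad pair. It satisfies $B\le T_0$, and (ii) yields the claim.

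Suppose $r>1$. Since $B$ centralizes $C_{\wt V_1}(J)\ne1$, it normalizes $\Sigma_1$. Then $\br M=\Sigma_1N_{\br T}(\Sigma_1)$ contradicts the claim, because $\br J\cap\Sigma_2\le O_2(\br M)$. So $r=1$.

Suppose $\Sigma\cong\Sym(m)$ with $m=2^n+1\ge5$. As $O_2(\br L)=1$ we have $\br L=\Sigma$. Choose notation so that $\br T$ fixes $m$ and $\br J=\gen{(1,2),(3,4),\ldots}$. Then $B$ centralizes the vector with support $\{1,2\}$, so $\br B\le C_{\br T}((1,2))$. Now $\br M=\Sym(\{1,2,m\})\,C_{\br T}((1,2))$ contradicts the claim, because $(3,4)\in O_2(\br M)$.

Since $\Sym(3)\cong\SL_2(2)$, we have $\Sigma\cong\SL_2(q)$ and $\br J\in\Syl_2(\Sigma)$. From $V=C_V(\Sigma)U$ we obtain $U=[U,\Sigma]$, and the rest of (a) follows. As $O_2(\br L)=1$, the group $\br L$ acts faithfully on $\wt U$, and it does so as a subgroup of $\Gamma\mathrm L_2(q)$. This gives (b) and $\br B=\br J$. Part (c) was proved in the first paragraph.
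\end{proof}

Set $Z_J=\Omega Z(J)$, $Q_1=B\cap Q$ and $X_0=O^2(L)$. A normal subgroup of $L$ whose image contains $\Sigma$ is not contained in $L^c$. So it supplements $T$ and contains $X_0$.

\begin{Lemma}\label{b:3}
$[Z_JV,X_0]\le V$, $Q_1\normal L$, $[Q,X_0]\le Q_1$ and $B\in\Syl_2(X_0B)$.
\end{Lemma}
\begin{proof}
Choose $E\in\cA(T)$ with $E\not\le Q$ and set $V_0=\Omega Z(J(Q))\normal L$. By Theorem~\ref{b:1}(c), $\cA(Q)\subseteq\cA(T)$ and $Z_JV\le V_0\le(E\cap Q)V$. Hence $[V_0,E]\le V$. As $X_0\le\gen{E^L}$ we obtain $[V_0,X_0]\le V$. So $Z_JV\normal L$ and $Q_1=C_Q(Z_JV)\normal L$. Since $[Q,B]\le Q_1$ and $X_0\le\gen{B^L}$, we also have $[Q,X_0]\le Q_1$.

Set $M=X_0B$. Then $(M\cap Q)B\in\Syl_2(M)$. The subgroup $(M\cap Q)/Q_1$ is central in $M/Q_1$, and $B/Q_1$ complements it in a Sylow $2$-subgroup. By Gasch\"utz's Theorem it is a direct factor of $M/Q_1$, whence $X_0Q_1\cap Q=Q_1$. If $q=2$ then $X_0\cap T\le Q$ and we are done. If $q>2$ then some $h\in X_0$ normalizes $QB$ and satisfies $\br B=[\br B,\br h]$. Now $h$ normalizes $B(QB)=B$, so $B=[B,h]Q_1\le X_0Q_1$. Thus $M\cap Q=Q_1$, as required.
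\end{proof}

\begin{proof}[Proof of the Block Theorem]
Only (d) remains. Choose $L_1$ minimal subject to $B\le L_1\le X_0B$ and $\br{L_1}=\Sigma$, and set $X=O^2(L_1)$. Then $L_1=XB$, $X\not\le L^c$ and $O_2(L_1)=Q_1$. The group $C_{L_1}(V)/Q_1$ has odd order, so the minimality of $L_1$ shows that it is the Frattini subgroup of $L_1/Q_1$.

Let $K$ be the largest characteristic subgroup of $B$ that is normal in $L_1$. By Lemma~\ref{b:3}, $[Z_JV,X]=[Z_JV,X,X]\le U$. So if $U\le K$ then $KZ_J\normal L_1$ and $Z\le Z_J\le K$, contrary to \eqref{eq:char}. Hence $U\not\le K$, and $UK/K$ contains a noncentral chief factor of $L_1$. Theorem~\ref{p:6}, applied to $L_1/K$, gives
\[
[Q_1,X]\le UK.
\]
The subgroup $\gen{U^{\Aut(B)}}K$ is characteristic in $B$ and properly contains $K$, so it is not normal in $L_1$. Hence it is not contained in $Q_1$, and $U^\alpha\not\le Q_1$ for some $\alpha\in\Aut(B)$. As $U$ centralizes $K$, so does $U^\alpha$. Thus $C_{L_1}(K)$ maps onto $\Sigma$. The minimality of $L_1$ gives $L_1=C_{L_1}(K)B$, so $[K,X]=1$. Then
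\[
[Q,X]=[Q,X,X,X]\le[UK,X]=U\le[Q,X].
\]
Finally, $U\le\Omega Z(Q)$. So for $g\in X$ the map $y\mapsto[y,g]$ is a homomorphism $Q\to U$, and its kernel contains $\Phi(Q)$.
\end{proof}

\begin{Corollary}\label{b:4}
\begin{enumerate}
\item[(a)] Let $UZ\le K\le Q$. Then $K$ has an uncontrolled $G$-automorphism and $\mu(N_S(K))\le\mu_0$. If $J$ normalizes $K$ then $J(N_S(K))=J$.
\item[(b)] $N_S(U)=N_S(R)=N_S(Q)=T$ and $C_S(U)=Q$.
\end{enumerate}
\end{Corollary}
\begin{proof}
(a). The group $X$ normalizes $K$ and $X\not\le L^c$. Apply Lemmas~\ref{lp:3}(a) and~\ref{p:2}(a).

(b). Let $K$ be $UZ$, $R$ or $Q$. Then $T\le N_S(K)$ and $R\le KC_S(K)$. Let $\psi$ be a morphism defined on $N_S(K)$ such that $K\psi$ is fully normalized. By Lemma~\ref{lp:3}(c), $\psi$ is controlled. So $(L_{K\psi},N_S(K\psi))$ is a bad pair, by (a) and Lemma~\ref{lp:2}. It satisfies (i), we have $J(N_S(K\psi))=J\psi$, and $R\psi\le O_2(L_{K\psi})$. Hence it satisfies (ii), and (iii) gives $|N_S(K\psi)|\le|T|$. Thus $N_S(K)=T$. Since $N_S(U)\le N_S(UZ)$, the result follows.
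\end{proof}

\section{Linked subgroups}\label{l}
Let $\alpha,\beta\in\Aut(J)$. Since $R^\alpha=C_J(U^\alpha)$, the three conditions
\[
[U^\alpha,U^\beta]\ne1,\qquad U^\alpha\not\le R^\beta,\qquad U^\beta\not\le R^\alpha
\]
are equivalent. So they depend only on $R^\alpha$ and $R^\beta$. When they hold we say that $R^\alpha$ and $R^\beta$ are \emph{linked}.

\begin{Lemma}\label{l:1}
There exists $x\in SA$ that normalizes $B$ and is such that $R$ and $R^x$ are linked. If $B\ne B(S)$ then $x$ may be chosen in $S$.
\end{Lemma}
\begin{proof}
Set $N=SA$ if $B=B(S)$ and $N=N_S(B)$ otherwise, and let $K=\gen{U^N}Z\le B$. Every $G$-automorphism of $K$ is controlled. This follows from Corollary~\ref{u:4}(a) in the first case, and from Lemmas~\ref{p:2}(b) and~\ref{lp:3}(a) in the second. By Corollary~\ref{b:4}(a), $K\not\le Q$. So $[U,U^x]\ne1$ for some $x\in N$.
\end{proof}

\begin{Lemma}\label{l:2}
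Let $\alpha\in\Aut(J)$, set $U^*=U^\alpha$ and $R^*=R^\alpha$, and suppose that $R$ and $R^*$ are linked.
\begin{enumerate}
\item[(a)] $J=UR^*=U^*R=UU^*(R\cap R^*)$ and $U\cap R^*=C_U(J)$.
\item[(b)] Let $u\in U\setminus R^*$, $u^*\in U^*\setminus R$ and $c\in C_Q(U^*)$. Then $(uu^*c)^2\ne1$.
\item[(c)] $R^*$ is the only $\Aut(J)$-conjugate of $R$ that is linked to $R$.
\item[(d)] $\Omega Z(R)=UZ_J$. The group $Y=[U,U^*]$ equals $[\Omega Z(R),\Omega Z(R^*)]$, lies in $Z_J$ and maps onto $C_{\wt U}(J)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a). By Theorem~\ref{b:1}(a),(c), every element of $J\setminus R$ has centralizer $C_U(J)$ in $U$, and this has index $q$. So $|U:U\cap R^*|=q=|J:R^*|$. The rest follows by symmetry.

(b). We have $(uu^*c)^2=[u,u^*]c^2$. Now $X$ centralizes $c^2\in\Phi(Q)$. It does not centralize $[u,u^*]$, whose image in $\wt U$ is nontrivial.

(c). By (a) and (b), every involution of $J$ lies in $R\cup R^*$. So every member of $\cA(J)$ lies in $R$ or in $R^*$. Those in $R$ contain $U$, and so do not lie in $R^*$. Hence $\cA(R^*)=\cA(J)\setminus\cA(R)$. If $E\in\cA(R^*)$ then $E=U^*(E\cap R)$, and $E\cap R\le J(R)$ by Theorem~\ref{b:1}(c). Thus $J=U^*J(R)$. As $U^*\cap R\le Z_J\le J(R)$ we obtain $R=J(R)$. Then $R^*=J(R^*)=\gen{\cA(J)\setminus\cA(R)}$, which does not depend on $\alpha$.

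(d). This follows from (a), since $\Omega Z(R)\cap R^*=Z_J$, $Y\le U\cap U^*$ and $Y=[U,J]$.
\end{proof}

Thus the $\Aut(J)$-conjugates of $R$ fall into linked pairs, and by (d) each pair determines a conjugate of $Y$. From now on $x$ is as in Lemma~\ref{l:1}, $U^*=U^x$ and $R^*=R^x$.

\section{The weakly closed case}\label{w}
\begin{Theorem}\label{w:1}
$J\ne J(S)$.
\end{Theorem}
\begin{proof}
Assume $J=J(S)$. Then $N=N_G(J)$ is $A$-invariant and solvable. The orbit of $R$ under $NA$ contains $R^*$, so it is a union of linked pairs. Let $Y=Y_1,\ldots,Y_m$ be the corresponding conjugates of $Y$, one for each pair, and set $Y_0=Y_1\cdots Y_m\le Z_J$. For $i>1$, the conjugates of $U$ and $U^*$ that define $Y_i$ lie in $R$. Hence
\begin{equation}\label{eq:phi}
Y_i\le\Phi(Q)\quad\text{for all $i>1$.}
\end{equation}

Suppose $q=2$. Then $|Y|=2$ and $Y\not\le\Phi(Q)$, because $C_U(X)=1$. By \eqref{eq:phi} and transitivity, $Y_0$ is the direct product of the groups $Y_i$. The product of their generators is an involution fixed by $A$, a contradiction.

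So $q>2$. Choose $h\in N_X(B)$ of odd order such that $\br h$ has order $q-1$. Then $h\in N$, and $h$ normalizes $R$ and hence $R^*$. It induces Singer cycles on $J/R\cong\br J$ and on $J/R^*\cong\wt U/C_{\wt U}(J)$. By \eqref{eq:phi} it centralizes $Y_i$ for all $i>1$. So $[Y_0,h]=[Y,h]$, a group of order $q$ on which $h$ induces a Singer cycle. Each conjugate of $h$ under $NA$ has the same properties with respect to some linked pair.

Let $h_1$ and $h_2$ be two such conjugates. We claim that they commute on each $Y_i$, and may assume $i=1$. The claim is clear if either of them centralizes $Y$. Otherwise both normalize $R$ and $R^*$ and induce Singer cycles on $J/R$ and on $J/R^*$. Since $N$ is solvable, Lemma~\ref{p:7} implies that $[h_1,h_2]$ centralizes these quotients. By Lemma~\ref{l:2} it then centralizes $\Omega Z(R^*)/Z_J$ and $\Omega Z(R)/Z_J$, and hence $Y$. This proves the claim.

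So $h_1$ and $h_2$ commute on $Y_0$. Then $[Y_0,h_1,h_2]$ is a subgroup of $[Y_0,h_1]\cap[Y_0,h_2]$ invariant under both elements. By irreducibility, either $[Y_0,h_1]=[Y_0,h_2]$ or $h_2$ centralizes $[Y_0,h_1]$. Consequently the product of the distinct groups $[Y_0,h^g]$, $g\in NA$, is direct. Its elements with every component nontrivial are permuted transitively by $\gen{h^{NA}}\le N$, and they form an $NA$-invariant set. This set is an $A$-invariant class of involutions of $N$, contrary to admissibility.
\end{proof}

\section{The dihedral case}\label{d}
By Theorem~\ref{w:1} we have $B\ne B(S)$, so $x$ is chosen in $S$. The result below finishes the proof of the Main Theorem.

\begin{Theorem}\label{d:1}
$A$ centralizes an involution of $S$.
\end{Theorem}

Set $Q^*=Q^x=C_S(U^*)$.

\begin{Lemma}\label{d:2}
$T=T^x=N_S(U^*)$, and every involution of $JQ$ lies in $Q\cup Q^*$.
\end{Lemma}
\begin{proof}
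By Lemma~\ref{l:2}(c), $T$ normalizes $R^*$. So $T\le N_S(R^*)=T^x$ by Corollary~\ref{b:4}(b), and the first assertion follows. Now $Q$ centralizes $Y$. Theorem~\ref{b:1}(b), conjugated by $x$, gives $Q\le JQ^*=UQ^*$. Hence $JQ=U^*Q=UU^*(Q\cap Q^*)$. Apply Lemma~\ref{l:2}(b).
\end{proof}

\begin{Lemma}\label{d:3}
$q=2$.
\end{Lemma}
\begin{proof}
Assume $q\ge4$. By Theorem~\ref{w:1} and Lemma~\ref{p:2}(c) there is $E\in\cA(N_S(J))$ with $E\not\le J$. If $K=\gen{U^E}Z$ were contained in $Q$ then Corollary~\ref{b:4}(a) would give $E\le J(N_S(K))=J$. So $[U,U^a]\ne1$ for some $a\in E$. Then $R^a=R^*$, so $ax^{-1}\in T$ and $U^a=U^*$.

Set $E_1=E\cap T$, $E_2=E\cap Q$ and $2^e=|E:E_1|$, so that $e\ge1$. The involution $a$ centralizes $E_1$ and interchanges $Q$ and $Q^*$. So Lemma~\ref{d:2} gives $E_1\cap JQ=E_2$. As $T/JQ$ is cyclic, $|E_1:E_2|\le2$.

There are $2^e$ conjugates of $U$ under $E$, and $E_2$ centralizes all of them. Their centralizers in $J$ are distinct because $N_S(R)=N_S(U)$. They fall into linked pairs, and $a$ interchanges the two members of each pair. Choose one conjugate from each pair, including $U$, and let $U_0$ be the product of those chosen. Then $U_0$ is elementary abelian, and Lemma~\ref{l:2}(a) shows that $|U_0:C_{U_0}(U_0^a)|=q^{2^{e-1}}$. Since $a$ centralizes $U_0\cap E_2$, that group lies in $U_0^a$ and so in $C_{U_0}(U_0^a)$. As $E_2U_0$ is an elementary abelian subgroup of $N_S(J)$,
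\[
|E|\le2^{e+1}|E_2|\le q^{2^{e-1}}|E_2|\le|E_2U_0|\le|E|.
\]
Equality holds throughout. Hence $|E_1:E_2|=2$, $e=1$ and $U\cap E_2=C_U(J)$. But then $E_1$ centralizes $C_U(J)$, so $E_1\le JQ$ by Theorem~\ref{b:1}(b). Thus $E_1=E_2$, a contradiction.
\end{proof}

Now $U$ and $U^*$ are four-groups, and $D=UU^*$ is a dihedral group of order $8$ normalized by $T$. Let $\gen{z}=Z(D)$. Since $[U,J]=\gen{z}=[U^*,J]$, the group $P=C_S(z)$ contains $x$ as well as $T$. Let $\cV$ be the set of $P$-conjugates of $U$. By Theorem~\ref{b:1}(d) and Corollary~\ref{b:4}(b), every $V_1\in\cV$ satisfies
\begin{equation}\label{eq:four-group}
z\in V_1,\qquad z\notin\Phi(C_S(V_1)),\qquad N_S(C_S(V_1))=N_S(V_1).
\end{equation}
In particular, $V_1$ centralizes no element of $S$ whose square is $z$.

Choose $\Delta\le P$ maximal subject to being a dihedral group that contains $D$, is normalized by $T$ and has all its four-subgroups in $\cV$. Then $Z(\Delta)=\gen{z}$. By a \emph{reflection} we mean a noncentral involution of a dihedral group.

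\begin{Lemma}\label{d:4}
$\Delta\normal C_S(z)$.
\end{Lemma}
\begin{proof}
Set $P_1=N_P(\Delta)$ and assume $P_1\ne P$. Choose $y\in N_P(P_1)\setminus P_1$, so that $\Delta\ne\Delta^y\normal P_1$. Choose a reflection $w\in\Delta^y\setminus\Delta$ and note that $\gen{z,w}\in\cV$. Write $\Delta=\gen{c}\gen{v}$ with $v$ a reflection, and let
\[
c^w=c^k,\qquad v^w=vc^j.
\]
Since $w$ does not centralize the elements of order $4$ in $\gen{c}$, we have $k\equiv3\bmod4$.

Suppose $j$ is odd. Then $\gen{v,w}=\Delta\gen{w}$ is dihedral of order $2|\Delta|$, and each of its four-subgroups is conjugate in it to $\gen{z,v}$ or $\gen{z,w}$. Also $c^j=[v,w]\in\Delta^y$, so $\Delta^y=\gen{c,w}$. Thus $\Delta\gen{w}=\Delta\Delta^y$, which is normalized by $T$. This contradicts the maximality of $\Delta$.

So $j$ is even. The congruence $(k-1)i+j\equiv0\bmod|\gen{c}|$ then has a solution $i$, and $w$ centralizes $V_1=\gen{z,vc^i}\in\cV$. The two classes of four-subgroups of $\Delta$ have the same size and both are invariant under $\Delta T$. So $|N_{\Delta T}(V_1)|=|T|=|N_S(V_1)|$, whence $N_S(V_1)\le\Delta T\le P_1$. Thus $C=C_S(V_1)$ contains $w$ and normalizes $\Delta^y$. Then $[C,w]\le\Phi(C)\cap\gen{c^y}$, and this is trivial because $z\notin\Phi(C)$. Comparing orders gives $C_S(\gen{z,w})=C$. An element of $P$ that conjugates $V_1$ to $\gen{z,w}$ therefore normalizes $C$. By \eqref{eq:four-group} it normalizes $V_1$. So $w\in V_1\le\Delta$, a contradiction.
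\end{proof}

\begin{Lemma}\label{d:5}
Let $t\in S$ be an involution that centralizes an element $b\in\Delta$ of order $4$. Then $t$ centralizes $\Delta$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{d:4}, $t$ normalizes $\Delta$. Let $v\in\Delta$ be a reflection. Then $vv^t$ lies in the cyclic maximal subgroup of $\Delta$ and is inverted by $t$. As $t$ centralizes $b$, we have $v^t\in\{v,vz\}$. If $v^t=vz$ then $tb$ centralizes $\gen{z,v}$ and has square $z$, contrary to \eqref{eq:four-group}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{d:1}]
Let $\cD$ be the set of $SA$-conjugates of $\Delta$. For $\Delta_i\in\cD$ let $z_i$ be its central involution and $b_i$ an element of order $4$. Then $\Delta_i\normal C_S(z_i)$, and $\gen{b_i}$ is characteristic in $\Delta_i$.

Call $\cX\subseteq\cD$ \emph{good} if any two members of $\cX$ with different centres commute. In that case the distinct central involutions of the members of $\cX$ form a basis of an elementary abelian group $Z_\cX$. Indeed, if $V_i$ is a four-subgroup of $\Delta_i\in\cX$ then $\Phi(C_S(V_i))$ contains each of the other involutions, but by \eqref{eq:four-group} it does not contain $z_i$. So if $\cD$ is good then the product of this basis is an involution centralized by $A$, as required.

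Let $\cX$ be a maximal good subset and assume $\cX\ne\cD$. The stabilizer $M$ of $\cX$ in $S$ contains every member of $\cX$. We claim that it also contains some $\Delta_0\in\cD\setminus\cX$. This is clear if $M=S$. Otherwise choose $y\in N_S(M)\setminus M$ and take $\Delta_0\in\cX^y\setminus\cX$. Note that $\Delta_0$ permutes the basis of $Z_\cX$.

First we show that $z_0$ centralizes $Z_\cX$. Suppose that $\Delta_1\in\cX$ and $z_2=z_1^{z_0}\ne z_1$. Then $b=b_1b_1^{z_0}$ centralizes $z_0$, so it normalizes $\gen{b_0}$. Hence $b^2=z_1z_2$ centralizes $b_0$, and $b_0$ stabilizes $\{z_1,z_2\}$. But then $z_0=b_0^2$ fixes $z_1$, a contradiction.

Next we show that $\Delta_0$ centralizes $Z_\cX$. Suppose that $\Delta_1\in\cX$, $y\in\Delta_0$ and $z_1^y\ne z_1$. By the previous paragraph $Z_\cX$ normalizes $\Delta_0$. So $[Z_\cX,\Delta_0]$ is a nontrivial normal subgroup of $\Delta_0$, and $z_0\in Z_\cX$. Then $\Delta_1$ centralizes $z_0$ and normalizes $\Delta_0$. Thus $b=b_1^{-1}b_1^y$ lies in $\Delta_0$. It has order $4$ and square $z_1z_1^y$, and $\Delta_1$ normalizes $\gen{b}$. If $v$ is a reflection of $\Delta_1$ then $z_1=[b,v]\in\gen{b}$. This gives $z_1=z_1z_1^y$, which is absurd.

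Finally, let $\Delta_1\in\cX$ with $z_1\ne z_0$. We have just shown that $\Delta_0$ centralizes $z_1$, so it normalizes $\Delta_1$ and $\gen{b_1}$. Then $z_0=b_0^2$ centralizes $b_1$, and Lemma~\ref{d:5} implies that $z_0$ centralizes $\Delta_1$. Hence $\Delta_0$ and $\Delta_1$ normalize each other. If their intersection were nontrivial it would contain $z_0$, forcing $z_0\in Z(\Delta_1)=\gen{z_1}$. So $[\Delta_0,\Delta_1]=1$. Therefore $\cX\cup\{\Delta_0\}$ is good, contrary to the maximality of $\cX$.
\end{proof}

Theorem~\ref{d:1} contradicts admissibility. This establishes the Main Theorem and, by Lemma~\ref{p:1}, the Fixed Point Free Theorem.

\end{document}
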